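\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\nin}{\nu_{\mathrm{in}}}
\newcommand{\nout}{\nu_{\mathrm{out}}}
\newcommand{\Eout}{\mathbb{E}_{\mathrm{out}}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\KL}{KL}
\let\emptyset\varnothing

\title{Monotone subarrays in every dimension}
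\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fishburn and Graham extended the Erd\H{o}s--Szekeres theorem to arrays: if $N$ is large enough, then every $d$-dimensional array of side $N$ has a monotone subarray of side $n$, and even a lexicographically ordered one. Random arrays show that $N$ must be exponential in a power of $n$ when $d\ge2$. For $d\ge3$, the known upper bounds are doubly exponential for monotone subarrays and triply exponential for lexicographic ones.

We prove that $N=2^{n^{C_d}}$ suffices for both problems in every dimension, which is best possible apart from the value of $C_d$. The subarray can moreover be found inside any prescribed dense set of cells. The main tool is a theorem which finds a pseudorandom weighted hypergraph inside a sparse set at a quasipolynomial cost.
\end{abstract}

\section{Introduction}
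\subsection{Background and main results}

The Erd\H{o}s--Szekeres theorem \cite{ES} says that among any $(n-1)^2+1$ distinct real numbers, listed in some order, there are $n$ which form a monotone subsequence. In 1993, Fishburn and Graham \cite{FG} introduced a version of this statement in higher dimensions. A \emph{$d$-dimensional array of side $N$} is an injective function $f\colon[N]^d\to\mathbb R$, and a \emph{subarray of side $n$} is its restriction to a product of $d$ sets of size $n$. An array is \emph{monotone} if, for each direction, the lines in that direction are all increasing or all decreasing. It is \emph{lex-monotone} if, after permuting the directions and reversing some of them, the order of the entries is the lexicographic order of their positions.

Let $M_d(n)$ and $L_d(n)$ be the least $N$ such that every $d$-dimensional array of side $N$ has, respectively, a monotone and a lex-monotone subarray of side $n$. Clearly $M_d(n)\le L_d(n)$. Fishburn and Graham proved that these numbers are finite, with bounds of Ackermann type, and used a random array to show that $L_d(n)\ge n^{(1-1/d)n^{d-1}}$ for $d\ge2$ and $n\ge3$. A random array also gives $M_d(n)\ge n^{\Omega_d(n^{d-1})}$.

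Buci\'c, Sudakov and Tran \cite{BST} lowered the upper bound on $M_d(n)$ to a double exponential for $d\le3$ (see also \cite{Lichev}) and to a triple exponential for all $d$. Gir\~ao, Kronenberg and Scott \cite{GKS} reached a double exponential in every dimension, and Mubayi \cite{Mubayi} improved its top exponent.

\begin{theorem}[\cite{GKS,Mubayi}]\label{thm:old}
For every $d\ge3$,
\[
M_d(n)\le 2^{2^{O_d(n^{d-1})}}\qquad\text{and}\qquad L_d(n)\le 2^{2^{2^{O_d(n^{d-2})}}}.
\]
\end{theorem}

This leaves the basic question, highlighted in \cite{GKS}, of whether $M_d(n)$ is singly or doubly exponential. For matrices it was answered by \c{C}i\c{c}eksiz, Jin, R\"aty and Tomon \cite{CJRT}, who showed that $M_2(n)\le2^{n^{4+o(1)}}$. We answer it in all dimensions, and for both notions of monotonicity.

\begin{theorem}\label{thm:main}
For every $d$ there is a constant $C_d$ such that, for all $n\ge2$,
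\[
M_d(n)\le L_d(n)\le 2^{n^{C_d}}.
\]
\end{theorem}

Thus $\log\log M_d(n)$ and $\log\log L_d(n)$ are both $\Theta_d(\log n)$ for every $d\ge2$. Theorem~\ref{thm:main} is a special case of a density statement.

\begin{theorem}\label{thm:density}
For every $d$ there is a constant $C_d$ with the following property. Let $n\ge2$, $0<\delta\le\frac12$ and $N\ge2^{(n\log(1/\delta))^{C_d}}$. Then for every array $f\colon[N]^d\to\mathbb R$, every set of at least $\delta N^d$ cells contains a lex-monotone subarray of side $n$.
\end{theorem}

\subsection{Discussion and corollaries}

The earlier bounds on $L_d(n)$ find a large monotone subarray and then look for a lex-monotone one inside it. For $d\ge3$, the second step costs an exponential in \cite{BST}. Our proof builds the lexicographic order directly.

In the same way, one would lose an exponential by first finding a large subgrid in a dense set and then applying Theorem~\ref{thm:main}. Theorem~\ref{thm:density} avoids this loss. Applied to the largest color class, it gives a common extension of the product Ramsey theorem and the Fishburn--Graham theorem.

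\begin{corollary}
Let $n,q\ge2$ and $N\ge2^{(n\log q)^{C_d}}$. If the cells of a $d$-dimensional array of side $N$ are colored with $q$ colors, then there is a monochromatic lex-monotone subarray of side $n$.
\end{corollary}

Theorem~\ref{thm:density} can also be read as a statement about blowups. A set of cells is a $d$-partite $d$-uniform hypergraph, an array orders its edges, and a subarray is a blowup of one edge. After passing to a dense $d$-partite subgraph, we obtain the following.

\begin{corollary}
For every $d$ there is $c_d>0$ such that the following holds for fixed $\delta>0$ and large $N$. Every edge-ordered $d$-uniform hypergraph with $N$ vertices and at least $\delta N^d$ edges contains a lexicographically ordered complete $d$-partite subgraph whose parts have size at least $(\log N)^{c_d}$.
\end{corollary}

Even without the ordering, a random hypergraph shows that the parts cannot be larger than a power of $\log N$ when $d\ge2$.

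\subsection{Organization}

Section~\ref{sec:outline} describes the argument informally. Section~\ref{sec:main} proves Theorem~\ref{thm:density} using a refinement theorem for weighted hypergraphs, which is proved in Section~\ref{sec:refine}. Section~\ref{sec:conclusion} lists some open questions.

We write $\log$ for the logarithm to base $2$. The symbol $\E$ denotes the uniform average over a finite set. A non-negative function $\mu$ is also treated as a measure, so that $\mu(g)=\E[\mu g]$ and $\mu(Z)=\E[\mu\one_Z]$. Given sets $X_i$, we write $X_S=\prod_{i\in S}X_i$, and $x_S$ is the projection of $x$ to $X_S$. Implicit constants depend only on $d$.

\section{Proof outlines}\label{sec:outline}
\subsection{Proof sketch of Theorem \ref{thm:density}}

Divide the cells into $2^D$ intervals of equal size according to their entries, and call the index of its interval the \emph{label} of a cell. We use a bounded number of precisions $D$, all polynomial in $n$.

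Suppose that we have blown up some directions, obtaining cells $c_1,\dots,c_p$ with increasing coarse labels, and that we now want $n$ vertices in another direction $z$. We try to move $z$ so that the fine label of one cell increases while all the other labels stay fixed. If such moves are usually available, then a walk of $(n-1)p$ moves, cycling through the cells, gives the required vertices. A set of label patterns in which every coordinate can be changed on its own is the structure underlying the dimension of Daniely and Shalev-Shwartz \cite{DS}.

If the moves are not available, then the fine label of one cell can be predicted from the labels of the others. Each other cell misses some coordinate of the given one. So the label can be computed, without looking at $z$ directly, from short messages which each depend on a proper subset of the coordinates. This is a protocol of the kind studied in multiparty communication complexity \cite{CFL}. Once its messages are fixed, the label no longer depends on $z$. We may then try to make $z$ the least significant direction. Repeating this reasoning leads to a sequence of messages along which the directions become irrelevant in blocks, in such a way that the walk cannot fail inside a block. We choose this sequence in advance, using Ramsey's theorem.

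We then blow up the blocks one at a time, from the least significant to the most significant. Throughout, the remaining choices are kept in product form, so that each step has only a polynomial cost. Gir\~ao, Hunter and Wigderson \cite{GHW} use an induction of this shape to find blowups of triangle-free graphs. There the remaining choices form a product of vertex sets. Here they are described by a product of weights, one for each subset of the directions.

The difficulty is that fixing a message, or blowing up a block, costs more bits than a label has. It could therefore destroy all variation in the labels which are still needed. We prevent this by keeping the weights pseudorandom.

\subsection{Proof sketch of the refinement theorem}

The pseudorandomness we need is a one-sided form of the linear forms condition of \cite{CFZ}: every small configuration has weighted count at most $2$, while the count of a single cell is not too small. We must restore this property after restricting to a set of relative measure $2^{-R}$, using weights of size at most $2^{R^{O(1)}}$. As in hypergraph regularity \cite{Gowers}, the weights on smaller sets of directions are much sparser and much more regular than those on larger sets.

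We choose the weights by maximizing a functional. Maximality shows that no weight has a density increment on a product of lower-order functions, which gives upper bounds for all counts. It remains to prove that such upper bounds force the expected number of cells. For a triangle, this is the decoupling inequality of Kelley, Lovett and Meka \cite{KLM}, which builds on \cite{KM} and was extended to all graphs in \cite{FHHK}. A counting theorem for hypergraphs, under a pseudorandomness hypothesis on links, appears in \cite{CC}. We prove the version that we need in Lemma~\ref{lem:counting}. Like Kelley, Lovett and Meka, we use H\"older's inequality with a large exponent to discard sparse factors. In place of their positivity argument we use the tensor powers of one $2\times2$ orthogonal matrix.

\section{Proof of Theorem \ref{thm:density}}\label{sec:main}

A \emph{$K$-grid} in $X=X_1\times\dots\times X_d$ consists of a sequence $x_{i,1},\dots,x_{i,K}$ in each $X_i$. Its \emph{cells} are the points $(x_{1,a_1},\dots,x_{d,a_d})$. We say that $f$ is \emph{lexicographic} on the grid if, for some ordering of the directions, the values of $f$ increase strictly with the lexicographic order of the index vectors $(a_1,\dots,a_d)$. We prove the following form of the theorem.

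\begin{theorem}\label{thm:grid}
For every $d$ there is $C$ such that the following holds for all integers $K\ge2$. Let $|X_i|\ge2^{K^C}$ for all $i$, let $f\colon X\to\mathbb R$ be injective, and let $Y\subseteq X$ have density at least $2^{-K}$. Then $Y$ contains a $K$-grid on which $f$ is lexicographic.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Apply Theorem~\ref{thm:grid} with $K=\max\{n^2,\lceil\log(1/\delta)\rceil\}$. Each of the $d$ sequences consists of distinct integers, so it has a monotone subsequence of length $n$. These subsequences span a lex-monotone subarray.
\end{proof}

\subsection{Weight systems}

Let $I$ be an ordered set of at most $d+1$ \emph{directions}, with a finite set $X_i$ for each $i\in I$. Subsets of $I$ are called \emph{types}. We write $U<S$ if the largest element of $U\triangle S$ lies in $S$. This linear order extends inclusion, and $S^-$ denotes the predecessor of a non-empty type $S$.

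A \emph{weight system} $\nu$ consists of a function $\nu_S\colon X_S\to[0,\infty)$ for each non-empty type $S$. Products over types always omit the empty type. We put
\[
\nu[S]=\prod_{V\subseteq S}\nu_V,\qquad \nu[S/U]=\prod_{V\subseteq S,\ V\not\subseteq U}\nu_V.
\]
A \emph{complex} $\cH$ has finitely many vertices, each with a direction. Its \emph{faces} are non-empty sets of vertices of distinct directions, and non-empty subsets of faces are faces. The type of a face is its set of directions, and $|\cH|$ is the number of faces. Give each vertex of direction $i$ a variable in $X_i$. We write $\nu[\cH]$ for the product of the weights of all faces, and $Z(\cH)=\E\,\nu[\cH]$.

Fix integers $R$ and $G$. A \emph{scale} is a family of integers $\gamma_S\ge R$, one for every type including $\emptyset$, such that $\gamma_U\ge\gamma_S^G$ whenever $U<S$. We always assume that $R$ is large in terms of $d$ and $G$.

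\begin{definition}\label{def:regular}
The weight $\nu_S$ is \emph{$(C,\eps)$-spread} if, for all functions $g_V\colon X_V\to[0,1]$ indexed by $V\subsetneq S$,
\begin{equation}\label{eq:spread}
\E\Big[\nu_S\prod_{V\subsetneq S}\nu_Vg_V\Big]\le(1+\eps)\Big(\Phi(S)+\sum_{\emptyset\ne U<S}2^{-\gamma_U^C}\Phi(U)\Big),
\quad\text{where}\quad
\Phi(U)=\E\prod_{V\subsetneq S,\ V<U}\nu_Vg_V.
\end{equation}
The system $\nu$ is \emph{$C$-regular} if every $\nu_S$ is $(C,0)$-spread and satisfies $\log\|\nu_S\|_\infty\le\gamma_{S^-}^{1/C}$.
\end{definition}

We will need to blow up some directions and regard the result as a single direction. Let $J$ be a non-empty initial segment of $I$. Take $t_i\ge1$ vertices in each direction $i\in J$, where $2^{|I|}\prod_{i\in J}(t_i+1)\le R$. Replace $J$ by a new first direction $*$, with $X_*=\prod_{i\in J}X_i^{t_i}$. For $S\subseteq I\setminus J$, keep $\nu_S$ and $\gamma_S$. Give the type $S\cup\{*\}$ the parameter $\gamma_{S\cup J}$. Its weight is half the product of the old weights of all faces which consist of the vertices in the directions $S$ and at least one vertex in a direction of $J$. We call this the \emph{merged system}.

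The next two results are proved in Section~\ref{sec:refine}.

\begin{lemma}\label{lem:basic}
Let $C\ge8$ and $G\ge C^2$, and let $\nu$ be $C$-regular. Then $Z(\cH)\le2$ whenever $|\cH|\le R$, and every merged system is $(C/2)$-regular.
\end{lemma}

\begin{theorem}[Refinement]\label{thm:refine}
For every $C'\ge8$ there is $C=C(d,C')\ge C'$ such that the following holds when $G\ge C^2$. Let $\nu$ be $C$-regular, let $\emptyset\ne F\subseteq I$, and let $\cS\subseteq X_F$ satisfy $\nu[F](\cS)\ge2^{-R}$. Then there is a weight system $w$, with $w_S=1$ for $S\not\subseteq F$, such that
\begin{enumerate}[(a)]
\item $w_F$ vanishes outside $\cS$, and $w_S\le2^{\gamma_S^C}$ for all $S$;
\item $\E\big[\nu[F]\,w[F]\big]=\Omega(1)$;
\item the system $\nu w=(\nu_Sw_S)_S$ is $C'$-regular.
\end{enumerate}
\end{theorem}

Suppose that the vertices of a complex $\cH$ are divided into \emph{inner} and \emph{outer} ones. Write $\nu[\cH]=\nin\nout$, where $\nin$ is the product over the faces with no outer vertex. Let $\Eout$ be the average over the outer variables.

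\begin{lemma}\label{lem:moments}
Let $\nu$ be as in Lemma~\ref{lem:basic}, and let $r\ge2$ be an integer with $r|\cH|\le R$.
\begin{enumerate}[(a)]
\item If $0\le g\le1$ depends only on the inner variables, then $\E[\nu[\cH]g]\le(2\nin(g))^{1/2}$.
\item If $Q\le2^{r-1}\nin$ is a measure of total mass at most $1$ on the inner variables, then $Q(\one_Z\Eout\nout)\le2Q(Z)^{1/2}$ for every set $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Gluing $r$ copies of $\cH$ along the inner vertices shows that $\nin((\Eout\nout)^r)\le2$, and the same holds with $2$ in place of $r$. Now (a) is the Cauchy--Schwarz inequality. In (b), H\"older's inequality gives the bound $2Q(Z)^{1-1/r}$.
\end{proof}

\subsection{Protocols}

A \emph{word} is a finite sequence of sets of directions. A \emph{protocol} for the word $F_1\cdots F_q$ assigns to each cell $x$ a sequence of $q$ messages, the $i$th of which is a function of $x_{F_i}$ and the earlier messages. It \emph{computes $\ell$ from $A$} on a set $Z$ if, on $Z$, the value $\ell(x)$ is a function of $x_A$ and the messages. We let $\tau(F)$ be the word which lists the sets $F\setminus\{u\}$ in increasing order of $u\in F$, and then lists them a second time.

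Fix a function $\ell$, a set of directions $A$, and a bound of $\Gamma$ bits on each message. For a measure $\mu$, let $\val_\omega(\mu)$ be the largest measure of a set on which some protocol for the word $\omega$ computes $\ell$ from $A$. This is a maximum of positive linear functionals, so it is monotone, homogeneous and subadditive in $\mu$. Also, $\val_{F\omega}(\mu)$ is the maximum of $\sum_t\val_\omega(\mu\one_{Z_t})$ over all partitions of $X_F$ into at most $2^\Gamma$ sets $Z_t$.

\begin{lemma}\label{lem:clean}
\begin{enumerate}[(a)]
\item Suppose that $\E\mu\le2$ and $\val_{F\omega}(\mu)\le\delta^2$, where $\delta>0$. For every measure $\beta$ on $X_F$ there is $Z\subseteq X_F$ with $\beta(Z)\le\delta$ such that every $w\colon X_F\to[0,\infty)$ vanishing on $Z$ satisfies
\[
\val_\omega(\mu w)\le\delta\beta(w)+2^{2-\Gamma}\|w\|_\infty.
\]
\item Let $w\colon X_F\to[0,2^{\Gamma/2}]$ be random, with mean at most $1$ at every point. For every measure $\mu$, the mean of $\val_\omega(\mu w)$ is at most $2(\val_{F\omega}(\mu)\,\E\mu)^{1/2}+2^{2-\Gamma/2}\E\mu$.
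\end{enumerate}
\end{lemma}

\begin{proof}
Call $W\subseteq X_F$ bad if $\val_\omega(\mu\one_W)>\delta\beta(W)+2^{2-\Gamma}$. Let $Z$ be the union of a maximal family of disjoint bad sets. The family has at most $2^{\Gamma-1}$ members, so $\delta\beta(Z)\le\val_{F\omega}(\mu)\le\delta^2$. No set disjoint from $Z$ is bad. Writing $w$ as a positive combination of the indicators of the sets $\{w\ge t\}$, $t>0$, proves (a).

For (b), scale so that $\E\mu=1$. Apply (a) with $\beta$ the marginal of $\mu$ on $X_F$ and $\delta^2=\val_{F\omega}(\mu)$. On average, $w\one_Z$ contributes at most $\beta(Z)\le\delta$, and the rest of $w$ at most $\delta+2^{2-\Gamma/2}$.
\end{proof}

\subsection{Choosing the order of the directions}

From now on we are in the setting of Theorem~\ref{thm:grid}. For an integer $D$, the \emph{$D$-bit label} of $x$ is $\lceil2^D\operatorname{rank}(x)/|X|\rceil$, where cells are ranked by their values under $f$. A cell with a smaller label has a smaller value.

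Let $C_*$ be a sufficiently large constant depending on $d$. No implicit constant below depends on $C_*$, and the constant $C$ of Theorem~\ref{thm:grid} is chosen last.

\begin{lemma}\label{lem:plan}
There are integers $\Lambda_1,\dots,\Lambda_{3d+3}\in[K,K^C]$ with $\Lambda_{s+1}\ge\Lambda_s^{C_*}$, a set $Y^\sharp\subseteq Y$ of density $2^{-O(\Lambda_1)}$, a word $F_1\cdots F_q$ with $q\le2d^3$, and sets
\[
[d]\supseteq A_0\supseteq A_1\supseteq\dots\supseteq A_q=\emptyset,\qquad A_0\ne\emptyset,\qquad B_i:=A_{i-1}\setminus A_i\subseteq F_i\subseteq A_{i-1},
\]
such that the following hold for every $j\in[d]$. Here $\ell_j$ is the $\Lambda_{3j}$-bit label and $\Gamma=\Lambda_{3d+3}$.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item There are a protocol $\Pi_j$ for $F_1\cdots F_q$, with messages of $d\Lambda_{3j+1}$ bits, and functions $\varphi_{j,i}$ for $0\le i\le q$, such that $\ell_j(x)=\varphi_{j,i}(x_{A_i},m)$ whenever $x\in Y^\sharp$ and $m$ lists the first $i$ messages of $\Pi_j$ at $x$.
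\item If $z\in B_i$, then no protocol for $F_1\cdots F_{i-1}\tau(F_i)$ with messages of $\Gamma$ bits computes $\ell_j$ from $A_{i-1}\setminus\{z\}$ on a subset of $Y^\sharp$ whose density in $X$ is at least $2^{-\Lambda_{3j-1}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Begin with $\Lambda_s=K^{C_*^{s-1}}$ for $s\le s_0$, where $s_0$ is large in terms of $d$. Consider a word $\omega$ of length at most $4d^3$, a set $A\subseteq[d]$, and indices $r<s<t$. Choose a maximal family of disjoint subsets of $X$, each of density at least $2^{-\Lambda_r}$, on each of which some protocol for $\omega$ with messages of $\Lambda_t$ bits computes the $\Lambda_s$-bit label from $A$. Let $W(\omega,A;r,s,t)$ be the union of this family.

For each $x\in Y$, color a triple $r<s<t$ by the set of pairs $(\omega,A)$ with $x\in W(\omega,A;r,s,t)$. There are $O(1)$ colors, so Ramsey's theorem gives a monochromatic set of $3d+3$ indices. On a set $Y_0\subseteq Y$ with $|Y_0|=\Omega(|Y|)$ we get the same indices and the same color $\cD$. Keep only these indices, and renumber them. For $2\le s\le3d+2$ we now have two facts.
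\begin{enumerate}[(i)]
\item If $(\omega,A)\in\cD$, then every subset of $Y_0$ has a subset of relative density at least $2^{-\Lambda_1}$ on which a protocol for $\omega$ with messages of $\Lambda_{s+1}$ bits computes the $\Lambda_s$-bit label from $A$. Indeed, $Y_0$ is covered by at most $2^{\Lambda_1}$ sets with such a protocol.
\item If $(\omega,A)\notin\cD$, then no protocol for $\omega$ with messages of $\Gamma$ bits does this on a subset of $Y_0$ whose density in $X$ is at least $2^{-\Lambda_{s-1}}$. This follows from the maximality of the family.
\end{enumerate}
Applying (i) and then (ii) with $s=3$ gives the following rules.
\begin{itemize}
\item If $(\omega,A)\in\cD$, then $(\omega\omega',A)\in\cD$, since extra messages can be ignored.
\item If $(\omega,A)\in\cD$, then $(\omega A,\emptyset)\in\cD$, since the last message can be the label.
\item If $(\omega F,A)\in\cD$, then $(\omega,A\cup F)\in\cD$, since the last message can be recovered from $x_F$ and the earlier ones.
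\end{itemize}

Call $(\omega,A)\in\cD$ \emph{minimal} if $(\omega,A')\notin\cD$ for all $A'\subsetneq A$. By (ii), the empty word together with $[d]$ lies in $\cD$. Choose $A_0$ to form a minimal pair with the empty word. Each class of the $\Lambda_2$-bit label has density at most $2^{1-\Lambda_2}$, so (i) shows that $A_0\ne\emptyset$.

Suppose that we have reached a minimal pair $(\omega,A)$ with $A\ne\emptyset$. Call $F\subseteq A$ \emph{decisive} if $(\omega F,A')\in\cD$ for some $A'\subsetneq A$. The set $A$ is decisive by the second rule. Let $F$ be decisive, and suppose that $(\omega\tau(F),A')\in\cD$ for some $A'\subsetneq A$. Take the shortest prefix $\omega'F'$ of $\tau(F)$ with this property. Then $(\omega\omega',A)$ is minimal, $F'$ is decisive for it, and $|F'|<|F|$. We replace $\omega$ by $\omega\omega'$ and $F$ by $F'$.

After at most $d$ replacements, $F$ is decisive and
\begin{equation}\label{eq:irreducible}
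(\omega\tau(F),A\setminus\{z\})\notin\cD\qquad\text{for all }z\in A.
\end{equation}
Choose $A'\subsetneq A$ with $(\omega F,A')$ minimal. The third rule and the minimality of $(\omega,A)$ give $A\setminus A'\subseteq F$. We continue from $(\omega F,A')$.

The set $A$ becomes empty after at most $d$ rounds, each adding at most $2d^2$ letters. This defines the $F_i$ and $A_i$, where $A_i=A_{i-1}$ unless $F_i$ ends a round. All words used have length at most $4d^3$. For each $j\in[d]$, apply (i) with $s=3j$ to the initial pair and to the pair at the end of each round, passing to a subset each time. Let $Y^\sharp$ be the final set. Running the protocols for a given $j$ in parallel gives (P1), and (P2) follows from \eqref{eq:irreducible} and (ii).
\end{proof}

\subsection{The inductive step}

Fix the objects given by Lemma~\ref{lem:plan}. Order $A_0$ so that $B_1$ comes first, then $B_2$, and so on, with the natural order inside each $B_i$. An additional direction $*$ precedes all of them. Give the elements $z$ of $B_i$, in increasing order, the numbers $j(z)=|A_i|+1,\dots,|A_{i-1}|$.

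Choose constants $C_0\ge C_1\ge\dots\ge C_{2d^3}=8$ with $C_{i-1}=2C(d,C_i)$, in the notation of Theorem~\ref{thm:refine}. Put $G=C_0^2$ and $R=\Lambda_{3d+2}$. Start from the scale on $\{*\}\cup A_0$ whose parameters are $R,R^G,R^{G^2},\dots$ in reverse order of the types. Since $C_*$ is large, $R\gamma_\emptyset\le\Gamma/4$. Merging does not change $\gamma_\emptyset$.

We write $\kappa$ for a quantity of size $\Lambda_1^{O(1)}$, which will be enlarged a bounded number of times. Every complex in the rest of this section has $\Lambda_{3d+1}^{O(1)}$ faces, and all moments used have order $\Lambda_{3d+1}^{O(1)}$. So the size conditions in Lemmas~\ref{lem:basic} and~\ref{lem:moments} always hold.

\begin{definition}
An \emph{$i$-state} consists of the following: a list $m_j$ of $i$ messages for each $j\le|A_i|$; a finite set $X_*$, each element of which specifies a $K$-grid in the directions $[d]\setminus A_i$; an ordering of those directions; and a $C_i$-regular weight system $\nu$ on $I=\{*\}\cup A_i$. Let $Y_\nu\subseteq X_{A_i}$ be the projection of the support of $\nu[I]$. We require the following.
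\begin{enumerate}[label=\textup{(S\arabic*)}]
\item $\E\,\nu[I]\ge2^{-\kappa}$.
\item If $\nu[I](a,T)>0$, where $a\in X_{A_i}$ and $T\in X_*$, then $f(a,\cdot)$ is lexicographic on $T$ for the given ordering. Moreover, every cell of $\{a\}\times T$ lies in $Y^\sharp$, and its first $i$ messages under $\Pi_j$ are $m_j$, for each $j\le|A_i|$.
\item Let $i'>i$, $z\in B_{i'}$ and $j=j(z)$. For the task of computing $\varphi_{j,i}(a,m_j)$ from $A_{i'-1}\setminus\{z\}$ with messages of $\Gamma$ bits,
\[
\val_{F_{i+1}\cdots F_{i'-1}\tau(F_{i'})}\big(\nu[A_i]\one_{Y_\nu}\big)\le2^{-\Omega(\Lambda_{3j-1})}.
\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:step}
For $1\le i\le q$, if there is an $(i-1)$-state, then there is an $i$-state.
\end{lemma}

We first deduce the theorem from this lemma.

\begin{proof}[Proof of Theorem \ref{thm:grid}]
We use induction on $d$. Let $Y_1$ be the set of $a\in X_{A_0}$ whose fiber in $Y^\sharp$ has at least half the density of $Y^\sharp$. Both $Y_1$ and these fibers have density $2^{-O(\Lambda_1)}$.

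Suppose that $A_0\ne[d]$, and fix $a\in Y_1$. Choose random subsets of a suitable size $2^{\kappa}$ in the fewer than $d$ directions outside $A_0$. With probability $2^{-O(\Lambda_1)}$, the fiber of $a$ has density $2^{-O(\Lambda_1)}$ in their product. By induction, it then contains a $K$-grid on which $f(a,\cdot)$ is lexicographic. Hence, after enlarging $\kappa$, a random $K$-grid with distinct entries has this property with probability at least $2^{-\kappa}$. By averaging, one grid $T_0$ and one ordering of its directions work for all $a$ in a set $Y_2\subseteq Y_1$ of density at least $2^{-\kappa}$, where $\kappa$ is enlarged again. If $A_0=[d]$, as happens when $d=1$, take $Y_2=Y^\sharp$ and let $T_0$ be the grid with no directions.

Put $X_*=\{T_0\}$. Give the largest type the weight $\one_{Y_2}$, and all other types the weight $1$. This system is $C_0$-regular and satisfies (S1) and (S2). Since $\one_{Y_2}$ is at most $2^{O(\Lambda_1)}$ times the marginal of $\one_{Y^\sharp}$, property (P2) gives (S3). So there is a $0$-state.

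By Lemma~\ref{lem:step}, there is a $q$-state. As $A_q=\emptyset$, properties (S1) and (S2) give a $K$-grid in $Y$ on which $f$ is lexicographic.
\end{proof}

\subsection{Proof of Lemma \ref{lem:step}}

Fix an $(i-1)$-state. Write $A=A_{i-1}$, $A'=A_i$, $B=B_i$, $F=F_i$ and $F'=F\setminus B$. For $a\in X_A$, put $a'=a_{A'}$. For $j\le|A|$, let $M_j(a_F)$ be the $i$th message of $\Pi_j$ when the earlier messages are $m_j$, and put $\varphi_j(a',v)=\varphi_{j,i}(a',(m_j,v))$. By (P1) and (S2), if $\nu[I](a,T)>0$, then every cell $x$ of $\{a\}\times T$ satisfies
\begin{equation}\label{eq:label}
\ell_j(x)=\varphi_{j,i-1}(a,m_j)=\varphi_j(a',M_j(a_F)).
\end{equation}
Let $\mu=\nu[A]\one_{Y_\nu}$, so that $\E\mu\le2$. We fix the coarse messages, then blow up $B$, and then restore regularity.

\paragraph{Fixing the coarse messages.}
For each $z\in A'$, the word in (S3) has the form $F\omega_z$. Apply Lemma~\ref{lem:clean}(a) to it with $\beta=\nu[F]$. Let $Z$ be the union of the resulting sets, so that $\nu[F](Z)\le2^{-\Omega(\Lambda_2)}$.

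Let $M=(M_j)_{j\le|A'|}$. It has $n_M=2^{O(\Lambda_{3|A'|+1})}$ possible values. For each value $m$, define
\[
\rho_m(a_{F'})=\E_{a_B}\big[\nu[F/F']\one_{M=m}\big],\qquad
\sigma_m(a')=\E_{a_B}\big[\nu[A/A']\one_{Y_\nu}\one_{a_F\notin Z}\one_{M=m}\big].
\]
Put $\eta=2^{-2\kappa-10}$, and let $Y_m\subseteq X_{A'}$ be the set where $\rho_m\ge\eta/n_M$ and $\sigma_m\ge\eta\rho_m$.

The points $a_F$ at which the first inequality fails for $m=M(a_F)$ have $\nu[F]$-measure at most $2\eta$. The points $a\in Y_\nu$ with $a_F\notin Z$ at which the second fails have $\nu[A]$-measure at most $\eta\sum_m\E[\nu[A']\rho_m]\le2\eta$. Apply Lemma~\ref{lem:moments}(a) to these two sets and to $Z$. By (S1),
\begin{equation}\label{eq:start}
\E\big[\nu[I]\,\one(a'\in Y_{M(a_F)})\big]\ge2^{-\kappa-1}.
\end{equation}

The sets $Y_m$ will give us (S3) for the new state. Let $w\colon X_{F'}\to[0,2^{\Gamma/4}]$ satisfy $\nu[F'](w)\le2$. Define $\tilde w$ on $X_F$ to be $w/\rho_m$ where $M=m$, $a_F\notin Z$ and $\rho_m\ge\eta/n_M$, and to be zero elsewhere. Then $\nu[F](\tilde w)\le2$ and $\tilde w\le2^{\Gamma/2}$. The marginal of $\mu\tilde w$ on $X_{A'}$ is at least $\eta\,\nu[A']w\one_{Y_m}$. By \eqref{eq:label} and the choice of $Z$, for every $z\in A'$,
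\begin{equation}\label{eq:alive}
\val_{\omega_z}\big(\nu[A']w\one_{Y_m}\big)\le\eta^{-1}\val_{\omega_z}(\mu\tilde w)\le2^{-\Omega(\Lambda_{3j(z)-1})}.
\end{equation}
On the left, the task is the one in (S3) for an $i$-state, with $m$ appended to the old messages.

\paragraph{Blowing up $B$.}
Let $\cH_h$ be a complex with $K^{O(1)}$ vertices in each of the first $h$ directions of $B$, one vertex in every other direction of $I$, and all possible faces. In each of those $h$ directions, a sequence of $K$ vertices is \emph{marked}. Vertices with directions in $F$ are inner, and the others are outer. An \emph{inner cell} is a face of type $F$. It is marked if its vertices in the first $h$ directions of $B$ are marked, and the $K^h$ marked cells are ordered lexicographically. An assignment of the inner variables gives each inner cell $c$ its messages $M_j(c)$.

\begin{claim}\label{cl:walk}
There is a value $m$ of $M$ with the following property. For each $0\le h\le|B|$ there are a complex $\cH_h$, a set $\cS$ of assignments of its inner variables, and a set $Y'\subseteq Y_m$, such that:
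\begin{enumerate}[(i)]
\item $\nin(\cS)\ge2^{-L}$, where $L=\Lambda_{3(|A'|+h)+1}^{O(1)}$;
\item for every inner cell $c$, we have $M(c)=m$ on $\cS$, and $M_j(c)$ is constant on $\cS$ for each $j\le|A'|+h$;
\item if $a'\in Y'$ and $c<c'$ are marked cells, then these constants satisfy $\varphi_j(a',M_j(c))<\varphi_j(a',M_j(c'))$ for some $j\le|A'|+h$;
\item $\Eout[\nout\one_{Y'}(a')]\ge2^{-\kappa}$ at every point of $\cS$.
\end{enumerate}
\end{claim}

\begin{proof}
For $h=0$, consider the points $a_F$ at which $\Eout[\nout\one(a'\in Y_{M(a_F)})]\ge2^{-\kappa-3}$. They contribute at least $2^{-\kappa-2}$ to \eqref{eq:start}. By Lemma~\ref{lem:moments}(a), they have $\nin$-measure at least $2^{-2\kappa-5}$. Choose the value $m$ which carries the largest part of this measure, let $\cS$ be that part, and put $Y'=Y_m$.

Suppose that the claim holds for some $h<|B|$. Let $z$ be the next direction of $B$, and let $j=j(z)=|A'|+h+1$. Let $b=d\Lambda_{3j+1}$ be the length of $M_j$, and put
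\[
p=K^h,\qquad t=(K-1)p,\qquad\theta=2^{-\kappa}/(20t).
\]
Write an inner assignment as $(e,y)$, where $y\in X_z$ and $e$ lists the other inner variables. Write $o$ for the outer variables. Let $P$ be the probability measure proportional to $\nin\one_\cS$. We factor
\[
\nout\one_{Y'}=\xi_0(e,o)\,\xi(e,o,y),
\]
where $\xi$ collects the faces in $\nout$ that contain the vertex of direction $z$. By Lemma~\ref{lem:moments}(b), applied to the complex without those faces, $P(\Eout\xi_0)\le2$.

Fix $e$ and a marked cell $c$. Partition $\{y:(e,y)\in\cS\}$ into at most $2^{pb}$ \emph{$c$-classes}, according to the values of $M_j$ at the marked cells other than $c$. The \emph{size} of a class is its measure under the product of the inner weights involving $y$. Call the class \emph{large} if its size is at least $2^{-L'}$. The assignments lying in some class which is not large have $\nin$-measure at most $2p2^{pb-L'}$. By Lemma~\ref{lem:moments}(a), they contribute at most $2^L(4p2^{pb-L'})^{1/2}$ to $P(\Eout\xi_0\xi)$. We choose $L'=\Lambda_{3j+1}^{O(1)}$ so that this is at most $\theta$.

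A \emph{$c$-move} replaces $y$ by a sample $y'$ from $P$, conditioned on $e$ and on the $c$-class of $y$. Let $\lambda_c(y)=\varphi_j(a',M_j(c))$ be the label of $c$ at $(e,o,y)$. Let $Q_c$ be the law of $(e,y,y')$, where $(e,y)$ has law $P$, restricted to the event that the $c$-class is large. We show in Claim~\ref{cl:collision} below that
\begin{equation}\label{eq:collision}
\chi_c:=Q_c\Big(\Eout\big[\xi_0\,\xi(y)\,\xi(y')\,\one(\lambda_c(y)=\lambda_c(y'))\big]\Big)\le\theta^2.
\end{equation}

Let $c_1,\dots,c_t$ run through the marked cells $K-1$ times. For fixed $(e,o)$, define sets $W_t\supseteq\dots\supseteq W_0$ as follows. The set $W_t$ consists of those $y$ whose classes are all large. The set $W_{s-1}$ consists of those $y\in W_s$ for which a $c_s$-move gives
\[
\xi(y')\,\one\big(y'\in W_s,\ \lambda_{c_s}(y')>\lambda_{c_s}(y)\big)
\]
a mean of at least $\theta$.

Consider one large $c_s$-class, and weight the conditional law on it by $\xi$. Let $\pi_1,\pi_2,\dots$ be the masses of the level sets of $\lambda_{c_s}$. Looking at an element of $W_s\setminus W_{s-1}$ in this class with the smallest label, we see that $W_s\setminus W_{s-1}$ has mass at most
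\[
\theta+\max_v\pi_v\le2\theta+\theta^{-1}\sum_v\pi_v^2.
\]
Multiply by $\xi_0$, and average over the classes, $e$ and $o$. Each of the $t$ steps loses at most $4\theta+\chi_{c_s}/\theta\le5\theta$. By (iv),
\[
P\big(\Eout[\xi_0\,\xi\,\one_{W_0}]\big)\ge2^{-\kappa}-\theta-5t\theta\ge2^{-\kappa-1}.
\]

Form $\cH_{h+1}$ by taking $t+1$ vertices $y_0,\dots,y_t$ in direction $z$, and mark $y_0,y_p,y_{2p},\dots,y_t$. Sample $(e,y_0)$ from $P$, and obtain $y_s$ from $y_{s-1}$ by a $c_s$-move. Let $Q$ be the resulting law, restricted to the event that all classes used are large. On $\cH_{h+1}$ we have $Q\le2^{L+tL'}\nin$. Call the walk \emph{increasing} for $a'$ if $\lambda_{c_s}(y_s)>\lambda_{c_s}(y_{s-1})$ for all $s$. By the definition of the sets $W_s$,
\[
Q\big(\Eout[\nout\one_{Y'}\one(\text{increasing})]\big)\ge\theta^t2^{-\kappa-1}=:2^{-\kappa'},
\]
where $\kappa'=\Lambda_1^{O(1)}$. By Lemma~\ref{lem:moments}(b), the inner assignments at which this outer average is at least $2^{-\kappa'-1}$ have $Q$-measure at least $2^{-2\kappa'-4}$.

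Partition these assignments, within the support of $Q$, by the values of $M_j$ at all inner cells. Let the new $\cS$ be the part of largest $Q$-measure. On it, whether the walk is increasing depends only on $a'$. Let the new $Y'$ consist of those $a'$ in the old $Y'$ for which it is. Properties (i) and (iv) hold by construction, and (ii) holds because each $(e,y_s)$ lies in the old $\cS$.

For (iii), two marked cells which differ in the first $h$ directions of $B$ are separated as before. A $c$-move does not change the label of any marked cell other than $c$. So an increasing walk has $\lambda_c(y_0)<\lambda_c(y_p)<\dots<\lambda_c(y_t)$ for every $c$, which separates the remaining pairs.
\end{proof}

The estimate \eqref{eq:collision} is where we use the fact that the word $\tau(F)$ cannot eliminate $z$.

\begin{claim}\label{cl:collision}
In the setting above, $\chi_c\le2^{-\Omega(\Lambda_{3j-1})}$. In particular, \eqref{eq:collision} holds.
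\end{claim}

\begin{proof}
Let $a_F$ be the point of $X_F$ given by the cell $c$ at $(e,y)$. Together with the outer variables in the directions $A\setminus F$, it forms a point $a\in X_A$. For each value $v$ of $M_j$, put
\[
g_v(a)=\one_{Y_\nu}(a)\,\one\big(\varphi_j(a',M_j(a_F))=\varphi_j(a',v)\big),\qquad
\alpha(a_F,v)=\E_{a_{A\setminus F}}\big[\nu[A/F]\,g_v\big].
\]
Work in the complex with two vertices $y,y'$ in direction $z$, where $Q_c\le2^{L+L'}\nin$. Let $v'$ be the value of $M_j(c)$ at $(e,y')$. Then $\chi_c\le Q_c(\Eout[\nout g_{v'}])$, since a term of positive weight has $a\in Y_\nu$.

We first show that $\bar\alpha:=Q_c(\alpha(a_F,v'))$ is small. Given $e$ and the $c$-class, $v'$ is independent of $y$. So there is a deterministic rule $\hat v$, depending only on $e$ and on the values of $M_j$ at the other marked cells, such that on $\cH_h$
\[
\bar\alpha\le2^L\,\E\big[\nin\,\nu[A/F]\,g_{\hat v}(a)\big].
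\]
Call the inner vertices of $\cH_h$ outside $c$ \emph{extra}. Write $\nin=\nu[F](a_F)\prod_uw_u$, where $u$ runs over the first $h$ directions of $B$, and $w_u$ collects the inner faces whose last extra vertex has direction $u$. Thus $w_u$ depends only on $a_{F\setminus\{u\}}$ and the extra variables in directions up to $u$, and $w_u\le2^{R\gamma_\emptyset}\le2^{\Gamma/4}$.

Let $\bar w_u$ be the average of $w_u$ over the extra variables in direction $u$. Then $\E[\nin\nu[A/F]\bar w_u]\le2$, as this is the count of a complex. For a parameter $H>0$, put $w_u'=2^{-H}w_u\one(\bar w_u\le2^H)$. Markov's inequality gives
\begin{equation}\label{eq:alpha}
\bar\alpha\le2^L\Big(2d\,2^{-H}+2^{dH}\,\E\Big[\nu[A]\,g_{\hat v}\prod_uw_u'\Big]\Big).
\end{equation}

Fix the extra variables. Every other marked cell differs from $c$ in some direction $u$, so its message is a function of $a_{F\setminus\{u\}}$. All these messages can therefore be sent along the second half $\tau'$ of $\tau(F)$. From them and $a_{A\setminus\{z\}}$ one obtains $\varphi_j(a',\hat v)$. By \eqref{eq:label}, the last average in \eqref{eq:alpha} is thus at most the mean of $\val_{\tau'}(\mu\prod_uw'_u)$ over the extra variables, for the task associated with $z$ in (S3).

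Expose the extra variables one direction at a time, and apply Lemma~\ref{lem:clean}(b) along the first half of $\tau(F)$. We use the random weight $w_u'$ for the letter $F\setminus\{u\}$ when it is defined, and the weight $1$ otherwise. The mean total mass stays at most $2$. By the Cauchy--Schwarz inequality, each letter changes a bound $x$ on the mean value into the bound $2\sqrt{2x}+2^{3-\Gamma/2}$. Starting from (S3), we conclude that the last average in \eqref{eq:alpha} is at most $2^{-\Omega(\Lambda_{3j-1})}$. Take $H$ to be a small constant multiple of $\Lambda_{3j-1}$. Since $L=\Lambda_{3j-2}^{O(1)}$, we get $\bar\alpha\le\zeta^2$ for some $\zeta=2^{-\Omega(\Lambda_{3j-1})}$.

We now return to $\chi_c$. The event $\alpha(a_F,v')>\zeta$ has $Q_c$-measure at most $\zeta$, so it contributes at most $2\sqrt\zeta$ by Lemma~\ref{lem:moments}(b). Let $r=\lceil L+L'+b+1\rceil$. By H\"older's inequality, the complementary event contributes at most
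\[
\Big(2^{L+L'}\sum_v\E\big[\nin\,\one(\alpha(a_F,v)\le\zeta)\,(\Eout[\nout g_v])^r\big]\Big)^{1/r}.
\]
Expand the $r$th power using $r$ copies of the outer vertices. Apart from the weights, each summand depends only on $a_F$ and the $r$ copies of $a_{A\setminus F}$. Lemma~\ref{lem:moments}(a), with these as the inner variables, bounds it by
\[
\big(2\,\E[\nu[F]\,\one(\alpha\le\zeta)\,\alpha^r]\big)^{1/2}\le2\zeta^{r/2}.
\]
There are at most $2^b$ values of $v$, so this contribution is also at most $2\sqrt\zeta$. Hence $\chi_c\le4\sqrt\zeta$.
\end{proof}

\paragraph{Restoring regularity.}
Apply Claim~\ref{cl:walk} with $h=|B|$. For an inner assignment $s$ and $T\in X_*$, write $\nout=\nu_1(s,T)\nu_2$, where $\nu_2$ collects the faces with a vertex in a direction of $A\setminus F$. Let
\[
\cS^\sharp=\big\{(s,T):s\in\cS,\ \E_{a_{A\setminus F}}[\nu_2\one_{Y'}]\ge2^{-\kappa-2}\big\}.
\]
Under the probability measure proportional to $\nin\one_\cS$, the mean of $\E_T\nu_1$ is at most $2$, by Lemma~\ref{lem:moments}(b). So (i) and (iv) give $\E[\nu[\cH_h]\one_{\cS^\sharp}]\ge2^{-L-\kappa-1}$. By Lemma~\ref{lem:moments}(a), the set $\cS^\sharp$ has $\nin\nu_1$-measure at least $2^{-2L-2\kappa-3}$.

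Merge the vertices of $\cH_h$ in the directions $\{*\}\cup B$, which form an initial segment of $I$. The merged system $\nu^\sharp$ on $I'=\{*\}\cup A'$ is $(C_{i-1}/2)$-regular. The set $\cS^\sharp$ is now a subset of $X_{\{*\}\cup F'}$ with $\nu^\sharp[\{*\}\cup F']$-measure at least $2^{-R}$. Let $w$ be given by Theorem~\ref{thm:refine}. Obtain $\nu'$ from $\nu^\sharp w$ by multiplying the weight of the largest type $I'$ by $\one_{Y'}(a')$. This only decreases the left side of \eqref{eq:spread}, so $\nu'$ is $C_i$-regular.

Append $m$ to the old messages. An element of the new $X_*$ specifies the $K$-grid formed by its marked vertices and its old grid. We make the directions of $B$ more significant than the old ones. Property (S1) follows from Theorem~\ref{thm:refine}(b) and the definition of $\cS^\sharp$.

At a point where $\nu'[I']>0$, we have $s\in\cS$ and $a'\in Y'$, and every face of $\cH_h$ has positive $\nu$-weight. Two cells of the new grid with the same $B$-coordinates are correctly ordered by the old (S2). Two cells with different $B$-coordinates are correctly ordered by \eqref{eq:label} and Claim~\ref{cl:walk}(iii). The messages are correct by Claim~\ref{cl:walk}(ii). This proves (S2).

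Finally, $\nu'[A']=\nu[A']w[F']$ and $Y_{\nu'}\subseteq Y_m$. We have $w[F']\le2^{\Gamma/4}$ by Theorem~\ref{thm:refine}(a), and $\nu[F'](w[F'])\le2$ by Lemma~\ref{lem:basic}. So \eqref{eq:alive} gives (S3), and the lemma is proved.\qed

\section{Proof of Theorem \ref{thm:refine}}\label{sec:refine}

We first derive upper bounds on counts from spreadness, and prove Lemma~\ref{lem:basic}. We then prove a matching lower bound, and use it to construct the weights.

\subsection{Preliminary lemmas}

By scaling, \eqref{eq:spread} extends to arbitrary non-negative $g_V$, provided that the term indexed by $U$ in the sum is multiplied by $\prod_{V\subsetneq S,\,V\ge U}\|g_V\|_\infty$. We call this the \emph{scaled form} of \eqref{eq:spread}.

\begin{lemma}\label{lem:inherit}
Let $C\ge2$. If $\nu_S$ is $(C,\eps)$-spread and each $\nu_V$ with $V\subsetneq S$ is multiplied by a function $0\le w_V\le2^{\gamma_V^{C-1}}$, then $\nu_S$ is $(C-1,\eps)$-spread in the new system.
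\end{lemma}

\begin{proof}
Apply the scaled form to the functions $w_Vg_V$. The coefficient of the term indexed by $U$ is at most $2^{-\gamma_U^C+O(\gamma_U^{C-1})}\le2^{-\gamma_U^{C-1}}$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $C\ge4$, and suppose that every $\nu_S$ is $(C,\eps)$-spread and at most $2^{\gamma_{S^-}}$.
\begin{enumerate}[(a)]
\item If, for all $V$, each face of $\cH$ of type $V$ lies in at most $\gamma_V^{C-2}$ faces, then
\[
Z(\cH)\le\big((1+\eps)(1+2^{-R})\big)^{|\cH|}.
\]
\item Let $|\cH|\le R$. For each $V$ in some family of types, let $W_V$ be a set of vertices with directions in $V$, and let $0\le g_V\le1$ depend only on the variables in $W_V$. For a type $U$, or for $U=\infty$, let $\cG_U$ consist of the faces contained in some $W_V$ with $V<U$, and put $\Psi(U)=\E[\nu[\cG_U]\prod_{V<U}g_V]$. Then
\[
\E\Big[\nu[\cH]\prod_Vg_V\Big]\le(1+\eps)^{|\cH|}\Big(\Psi(\infty)+\sum_U2^{-\gamma_U^{C-1}}\Psi(U)\Big),
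\]
where $U$ ranges over the non-empty types smaller than the largest type in $\cH$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e$ be a maximal face, of type $S$, and fix the variables outside $e$. Group the faces $e'\not\subseteq e$ by the type $V$ of $e'\cap e$, and apply the scaled form of \eqref{eq:spread} to the products over the groups. The group with $V=\emptyset$ is a constant factor. A face in any other group has a type strictly containing $V$, so its weight is at most $2^{\gamma_V}$. After averaging over the fixed variables, the main term is the count of $\cH-e$. The term indexed by $U$ is a multiple of the count of
\[
\cH^{e,U}=\{e'\in\cH:\text{the type of }e'\cap e\text{ is smaller than }U\},
\]
which is a subcomplex of $\cH-e$.

In (a), the multiple is at most $2^{-\gamma_U^C+O(\gamma_U^{C-1})}$. These numbers sum to at most $2^{-R}$, so (a) follows by induction on $|\cH|$.

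For (b), put $\Psi(\cH',U)=\E[\nu[\cH']\prod_{V<U}g_V]$ for subcomplexes $\cH'\supseteq\cG_U$. If $\cH'\ne\cG_U$, choose a maximal face $e\in\cH'\setminus\cG_U$. Once the variables outside $e$ are fixed, each $g_V$ with $V<U$ is a function of a proper subset of $e$ whose type is contained in $V$. We can therefore add it to one of the groups. Discarding factors $g_V\le1$ where necessary, we obtain
\[
\Psi(\cH',U)\le(1+\eps)\Big(\Psi(\cH'-e,U)+\sum_{\emptyset\ne U'<S}2^{-\gamma_{U'}^C+R\gamma_{U'}}\,\Psi\big((\cH')^{e,U'},\min\{U,U'\}\big)\Big).
\]
Note that $(\cH')^{e,U'}\supseteq\cG_{\min\{U,U'\}}$. Iterate this, starting from $\Psi(\cH,\infty)$. After at most $|\cH|$ steps we have at most $2^{|I|R}$ terms, each a multiple of some $\Psi(U)$. Apart from the powers of $1+\eps$, exactly one term is $\Psi(\infty)$, and every other term $\Psi(U)$ has coefficient at most $2^{-\gamma_U^C+R\gamma_U}$. This proves (b).
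\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
The bound $Z(\cH)\le2$ follows from Lemma~\ref{lem:upper}(a).

Consider a merged system. For fixed $S\subseteq I\setminus J$, the old types $S\cup J'$ with $J'\subseteq J$ are consecutive. So the map sending an old type $U$ to its merged type $\hat U$ preserves the order weakly, and $\gamma_U\ge\gamma_{\hat U}$. The weight of $S\cup\{*\}$ has at most $R$ factors, and its logarithm is at most $R\gamma_S^{1/C}\le\gamma_S^{2/C}$. The bounds on the other weights are unchanged.

To check spreadness of a merged type $\hat S$, apply Lemma~\ref{lem:upper}(b) to the complex of all old faces on the vertices of $\hat S$. We regard a test function of merged type $V\cup\{*\}$ as having old type $V\cup J$. Ignore the factors $\frac12$ for the moment. Then $\Psi(\infty)=\Phi(\hat S)$ and $\Psi(U)=\Phi(\hat U)$. We obtain \eqref{eq:spread} with exponent $C-2$, except that when $*\in\hat S$ the terms with $\hat U=\hat S$ increase the coefficient of $\Phi(\hat S)$. They increase it to at most $2$, which the factor $\frac12$ in the weight of $\hat S$ cancels. Halving the weights of smaller types preserves \eqref{eq:spread}.
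\end{proof}

\subsection{A counting lemma}

We identify a family of non-empty types which is closed under non-empty subsets with a complex having one vertex in each direction.

\begin{lemma}\label{lem:counting}
Let $\eps>0$ be a constant, let $R$ be large, and let $C\ge2^{d+2}+2$. Suppose that every $\nu_S$ is $(C,\eps)$-spread and satisfies $\log\|\nu_S\|_\infty\le\gamma_{S^-}^{1/2}$. Let $\cK$ be a complex of types such that $\E\,\nu[S]\ge1-\eps$ for all $S\in\cK$. Then $Z(\cK)\ge1-O(\eps)$.
\end{lemma}

\begin{proof}
We may assume that $\eps\le1$, and we use induction on $|\cK|$. If $\cK$ has at most one maximal face, there is nothing to prove. Otherwise, take distinct maximal faces $S$ and $S'$, and directions $z\in S\setminus S'$ and $z'\in S'\setminus S$. Put
\[
\psi=\tfrac18(3+3\nu_S+3\nu_{S'}-\nu_S\nu_{S'}),\qquad\Theta=\E\big[\nu[\cK-S-S']\,\psi\big].
\]
It suffices to show that $\Theta\le1+O(\eps)$, because then, by induction,
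\[
Z(\cK)=3Z(\cK-S-S')+3Z(\cK-S')+3Z(\cK-S)-8\Theta\ge1-O(\eps).
\]

We first remove the types containing both $z$ and $z'$, in decreasing order. At each stage we have a complex $\cH$ which is a union of $n$ \emph{cells}, each a copy of the remaining part of $\cK$. It has only one vertex in each of the directions $z$ and $z'$, and no two cells share a face of type $S$ or $S'$. Let $\Theta(\cH)$ be the average of the product of one factor $\psi$ for each cell and the weights of all faces of types other than $S$ and $S'$. Initially $\cH=\cK$ and $n=1$.

Let $T$ be the largest remaining type containing $z$ and $z'$, and let $r=2\gamma_{T^-}$. Write $\Theta(\cH)=\E[\alpha\beta\xi]$. Here $\beta$ is the product over the faces of type $T$, $\alpha$ is the product over the faces whose types are proper subsets of $T$, and $\xi$ is the average of all other factors over the variables with directions outside $T$. As $r$ is even, H\"older's inequality gives
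\begin{equation}\label{eq:holder}
|\Theta(\cH)|\le\|\beta\|_\infty^{1/r}\,(\E[\alpha\beta])^{1-1/r}\,(\E[\alpha\xi^r])^{1/r}.
\end{equation}
Now $\E[\alpha\xi^r]=\Theta(\cH')$, where $\cH'$ is obtained by deleting the faces of type $T$ and gluing $r$ copies of the result along the vertices with directions in $T$. It has $rn$ cells. Since $S$ and $S'$ are maximal in $\cK$, neither is contained in $T$, so $\cH'$ has the stated properties.

In each of these complexes, the number of cells containing a face of type $V$ is the product of the exponents $r$ used for the removed types $T\supsetneq V$. Each such exponent is at most $2\gamma_V$. So Lemma~\ref{lem:upper}(a) applies to these complexes and their subcomplexes, even after one vertex is doubled, and bounds their counts by $e^{O(\eps n)}$. In particular $\E[\alpha\beta]\le e^{O(\eps n)}$. Also $\|\beta\|_\infty^{1/r}\le2^{n/\sqrt R}$. Thus \eqref{eq:holder} gives
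\[
|\Theta(\cH)|^{1/n}\le e^{O(\eps)}|\Theta(\cH')|^{1/(rn)}.
\]
There are $O(1)$ stages. So it remains to prove that $|\Theta(\cH)|\le e^{O(\eps n)}$ when no face of $\cH$ contains both $z$ and $z'$.

Put $\pi_0=\frac34$ and $\pi_1=\frac14$. The reason for our choice of $\psi$ is that
\[
\psi=\sum_{i,j\in\{0,1\}}\sqrt{\pi_i\pi_j}\,O_{ij}\,\nu_S^i\nu_{S'}^j,\qquad\text{where}\qquad
O=\frac12\begin{pmatrix}1&\sqrt3\\ \sqrt3&-1\end{pmatrix}
\]
is an orthogonal matrix. For $s\in\{0,1\}^n$, put $\pi_s=\prod_c\pi_{s_c}$. Let $a_s$ be the average, over the variable of direction $z$, of the product of the weights of the faces containing that vertex, where the face of type $S$ in the cell $c$ is included only if $s_c=1$. Define $b_s$ in the same way from $z'$ and $S'$. Let $\alpha$ now be the product over the faces containing neither vertex. Then
\[
|\Theta(\cH)|=\Big|\E\Big[\alpha\sum_{s,s'}(O^{\otimes n})_{ss'}\sqrt{\pi_s}\,a_s\sqrt{\pi_{s'}}\,b_{s'}\Big]\Big|
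\le\Big(\sum_s\pi_s\E[\alpha a_s^2]\Big)^{1/2}\Big(\sum_s\pi_s\E[\alpha b_s^2]\Big)^{1/2}.
\]
Each of $\E[\alpha a_s^2]$ and $\E[\alpha b_s^2]$ counts a subcomplex of $\cH$ with one vertex doubled, so it is at most $e^{O(\eps n)}$. Since $\sum_s\pi_s=1$, the proof is complete.
\end{proof}

\subsection{The variational argument}

\begin{proof}[Proof of Theorem \ref{thm:refine}]
Put $D=\lceil C'\rceil+2^{d+4}$ and $C=2D+4$. Let $\eps>0$ be a sufficiently small constant depending on $d$; the constants in $O(\eps)$ do not depend on it. List the non-empty subsets of $F$ as $S_1<\dots<S_k=F$. Abbreviate $\nu_{S_l}$ and $\gamma_{S_l}$ to $\nu_l$ and $\gamma_l$, and let $\cK_l=\{S_1,\dots,S_l\}$.

By Lemma~\ref{lem:moments}(a), the points of $X_F$ at which some $\nu_l<2^{-3R}$ have $\nu[F]$-measure $O(2^{-3R/2})$. Delete them from $\cS$, so that now $\nu[F](\cS)\ge2^{-R-1}$.

\medskip\noindent\emph{The functional.}
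Put $\lambda_l=\gamma_{l+1}^{-2D}$ for $0\le l\le k-2$, and choose $\lambda_{k-1}\ge\frac12$ so that $\sum_{l<k}\lambda_l=1$. Let $\sigma_m=\sum_{l<m}\lambda_l$. For $1\le m<k$ we have
\begin{equation}\label{eq:lambda}
\lambda_m\ge\gamma_m^{-1}\qquad\text{and}\qquad\sigma_m\le2\gamma_m^{-2D}.
\end{equation}
For $0\le l<k$, put $\alpha_l=1+\eps\sum_{t=l+1}^k\nu_{l+1}\cdots\nu_t$. Given non-negative functions $u_l$ on $X_{S_l}$ for $1\le l<k$, let $P_l$ be the probability density on $X_F$ proportional to $u_1\cdots u_l\,\alpha_l$, and define
\[
\mathcal J(u)=\E\Big[\one_\cS\prod_{l=0}^{k-1}P_l^{\lambda_l}\Big].
\]
We set $\mathcal J(u)=0$ if some $P_l$ is undefined. Let $\mathcal J^*$ be the supremum of $\mathcal J$. H\"older's inequality gives $\mathcal J^*\le1$. The choice $u_l=\nu_l$ has $P_l\ge\eps\nu[F]/3$ for all $l$, so $\mathcal J^*\ge\eps2^{-R}/6$.

We fix $u_1,\dots,u_k$ in turn. Let $\nu^{(m)}$ be the system obtained from $\nu$ by replacing $\nu_1,\dots,\nu_m$ with $u_1,\dots,u_m$. Step $m$ will ensure the following.
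\begin{enumerate}[(i)]
\item $u_m=\nu_mw_m$, where $0\le w_m\le2^{\gamma_m^{C-1}}$.
\item $u_m$ is $(D-2m,O(\eps))$-spread in $\nu^{(m)}$.
\item $\E\,\nu^{(m)}[S_m]\ge1-O(\eps)$ and $\E[u_1\cdots u_m]\ge1-O(\eps)$.
\item If $m<k$, then $u_1,\dots,u_m$ extend to a sequence with $\mathcal J\ge e^{-\eps\sigma_{m+1}}\mathcal J^*$.
\end{enumerate}
By (i) and Lemma~\ref{lem:inherit}, the unchanged weights are $(C-1,0)$-spread in $\nu^{(m)}$. Also, since $G\ge C^2$, the weight of each type $S$ has logarithm at most $2\gamma_{S^-}^{1/C}\le\gamma_{S^-}^{1/C'}$. So once (i) and (ii) are known, Lemmas~\ref{lem:upper} and~\ref{lem:counting} apply to $\nu^{(m)}$.

Suppose that $u_1,\dots,u_{m-1}$ are fixed. Choose provisional $u_m,\dots,u_{k-1}$ maximizing $\mathcal J$. To see that the maximum exists, take a maximizing sequence, scaled so that $P_l=u_1\cdots u_l\alpha_l$ for $l\ge m$. Pass to a subsequence along which the $P_l$ converge and the $u_l$ converge in $[0,\infty]$, and replace infinite limits by zero. At a point where the limiting integrand is positive, all the $u_l$ have finite limits, and the new normalizing constants are at most $1$. So the limit is a maximizer.

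Write $S=S_m$ and $\sigma=\sigma_m$. We have $\mathcal J\ge e^{-\eps\sigma}\mathcal J^*$. Consider the probability density
\[
\mu=\mathcal J^{-1}\one_\cS\prod_lP_l^{\lambda_l},
\]
and let $\mu_S$ and $P_{l,S}$ denote marginals on $X_S$. Put $u_\partial=\prod_{S_l\subsetneq S}u_l$, and note that $\mu_S$ vanishes wherever $u_\partial$ does. Our final choice of $u_m$ will be
\begin{equation}\label{eq:choice}
u_m^{\mathrm{new}}=\one_W\,\mu_S/u_\partial
\end{equation}
for a subset $W$ of the support of $\mu_S$ with $\mu(W)\ge1-O(\eps)$.

If $m<k$ and we multiply the provisional $u_m$ by a function $h\ge0$ on $X_S$ with $\mu(h)>0$, then $\mathcal J$ is multiplied by $\mu(h^{1-\sigma})/\prod_{l\ge m}P_l(h)^{\lambda_l}$. Differentiating at $h=1$, and then applying the AM--GM inequality, gives
\begin{equation}\label{eq:first}
(1-\sigma)\mu_S=\sum_{l\ge m}\lambda_lP_{l,S}\qquad\text{and}\qquad\prod_{l\ge m}P_l(h)^{\lambda_l}\le\mu(h)^{1-\sigma}.
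\end{equation}
For $m=k$ both statements are trivial, since then $\sigma=1$.

\medskip\noindent\emph{Spreadness.}
Let $0\le g_V\le1$ for $V\subsetneq S$. Let $g$ be their product, and let $g_{\le l}$ be the product of those with $V\le S_l$. Put $\theta_l=\lambda_l/\sigma$ for $l<m$, and $h=\prod_{l<m}g_{\le l}^{\theta_l}$. Then $h\ge g$, and $h$ vanishes where $g$ does. We may assume that $\mu(g)>0$.

Multiply the weight of each $V\subsetneq S$ by $g_V$. If $m<k$, also multiply $u_m$ by $h/g$, taken to be zero where $g=0$. Before normalization, this multiplies $P_l$ by $g_{\le l}$ for $l<m$, and by $h$ for $l\ge m$. So $\mathcal J$ is multiplied by
\[
\frac{\mu(h)}{\prod_{l\ge m}P_l(h)^{\lambda_l}\prod_{l<m}P_l(g_{\le l})^{\lambda_l}},
\]
and this factor is at most $e^{\eps\sigma}$. With \eqref{eq:first}, we get
\[
\mu(g)\le\mu(h)\le e^\eps\prod_{l<m}P_l(g_{\le l})^{\theta_l}.
\]
For $l\le m-2$ we have $\theta_l\gamma_{l+1}^D\le\lambda_l\gamma_{l+1}^D/\lambda_{l+1}\le1/R$. So we may multiply $P_l(g_{\le l})$ by $2^{-\gamma_{l+1}^D}$ in this product at a negligible cost. The AM--GM inequality then gives
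\begin{equation}\label{eq:amgm}
\mu(g)\le(1+O(\eps))\Big(P_{m-1}(g)+\sum_{l\le m-2}2^{-\gamma_{l+1}^D}P_l(g_{\le l})\Big).
\end{equation}

Let $\Phi$ be as in \eqref{eq:spread}, formed with the weights already fixed. For $l<m$, the normalizing constant of $P_l$ is at least $1-O(\eps)$ by (iii), and
\[
u_1\cdots u_l\,\alpha_l=\nu^{(l)}[\cK_l]+\eps\sum_{t>l}\nu^{(l)}[\cK_t].
\]
Applying Lemma~\ref{lem:upper}(b) to each term, with the test functions $g_V$ for $V\le S_l$, gives
\[
P_l(g_{\le l})\le(1+O(\eps))\Big(\Phi(S_{l+1})+\sum_{\emptyset\ne U<S_{l+1}}2^{-\gamma_U^{D-2m+1}}\Phi(U)\Big).
\]
Here the error terms with $U\ge S_{l+1}$ have been absorbed into $\Phi(S_{l+1})$. Substitute this into \eqref{eq:amgm}. Since $\E[u_m^{\mathrm{new}}u_\partial g]\le\mu(g)$, property (ii) holds for every choice of $W$.

\medskip\noindent\emph{The size of the new weight.}
Let $\KL$ denote relative entropy, with natural logarithms. The definition of $\mu$ gives
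\[
\sum_l\lambda_l\KL(\mu\,\|\,P_l)=\ln(1/\mathcal J)\le R.
\]
Relative entropy is non-negative and does not increase on passing to marginals, so $\KL(\mu_S\,\|\,P_{m-1,S})\le R\gamma_m^{2D}$. The negative part of $\ln(\mu_S/P_{m-1,S})$ has $\mu$-mean at most $1$. Put $H=\exp(\gamma_m^{2D+2})$. By Markov's inequality, $\mu_S\le HP_{m-1,S}$ outside a set of $\mu$-measure at most $\eps$.

Let $\bar u$ be the product of those $u_l$ with $l<m$ and $S_l\not\subseteq S$. Averaging over $x_{F\setminus S}$, define the following functions on $X_S$:
\[
\xi_0=\E_{x_{F\setminus S}}\bar u,\qquad\xi_1=\E_{x_{F\setminus S}}\Big[\bar u\sum_{t=m}^k\nu_{m+1}\cdots\nu_t\Big].
\]
Then $P_{m-1,S}\le2u_\partial(\xi_0+\nu_m\xi_1)$. Put $\rho=P_{m-1,S}/(u_\partial(1+\nu_m))$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:upper}(a) for $\nu^{(m-1)}$,
\[
P_{m-1}(\rho)\le4\,\E\big[u_\partial(\xi_0^2+\nu_m\xi_1^2)\big]=O(1).
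\]
Thus the set where $\mu_S\le HP_{m-1,S}$ and $\rho>H^2$ has $\mu$-measure $O(1/H)$.

Let $W_1$ be the part of the support of $\mu_S$ outside these two exceptional sets. Then $\mu(W_1)\ge1-2\eps$. On $W_1$ we have $\nu_m\ge2^{-3R}$, and hence
\[
\mu_S/u_\partial\le H^3(1+\nu_m)\le H^3(2^{3R}+1)\nu_m\le2^{\gamma_m^{C-1}}\nu_m.
\]
So (i) holds whenever $W\subseteq W_1$. If also $\mu(W)\ge1-O(\eps)$, then the first part of (iii) is immediate from \eqref{eq:choice}, and the second follows from Lemma~\ref{lem:counting} applied to $\cK_m$. For $m=k$ we take $W=W_1$.

\medskip\noindent\emph{Staying near the maximum.}
Suppose that $m<k$. Scale the provisional $u_m$ so that $P_{m,S}=u_mu_\partial\xi$, where $\xi=\E_{x_{F\setminus S}}[\bar u\alpha_m]$. Lemma~\ref{lem:upper}(a), applied to the system obtained with $W=W_1$, gives $\mu(\xi\one_{W_1})\le3$. So the part of $W_1$ where $\xi>1/\eps$ has $\mu$-measure at most $3\eps$.

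Next let $Z=\{P_{m,S}<\mu_S/10\}$, and suppose that $\mu(Z)>0$. Put $r_l=P_l(Z)/\mu(Z)$. Multiplying $u_m$ by $\one_Z$ cannot increase $\mathcal J$, and $\sum_{l\ge m}\lambda_l(r_l-1)=0$ by \eqref{eq:first}. Therefore
\[
\sigma\ln\mu(Z)\le\sum_{l\ge m}\lambda_l\ln r_l=\sum_{l\ge m}\lambda_l(\ln r_l-r_l+1)\le-\lambda_m.
\]
In the last step we used that every term is non-positive and that $r_m\le1/10$. By \eqref{eq:lambda}, $\mu(Z)\le\eps$.

Take $W=(W_1\setminus Z)\cap\{\xi\le1/\eps\}$, so that (i)--(iii) hold. The ratio $h=u_m^{\mathrm{new}}/u_m=\one_W\mu_S\xi/P_{m,S}$ is at most $10/\eps$. By \eqref{eq:first} and (iii),
\[
\mu(h)\ge\lambda_mP_m(h)\ge\lambda_m\E[u_1\cdots u_{m-1}u_m^{\mathrm{new}}]\ge\lambda_m/2.
\]
Hence replacing $u_m$ by $u_m^{\mathrm{new}}$ multiplies $\mathcal J$ by at least
\[
\frac{\mu(h^{1-\sigma})}{\mu(h)^{1-\sigma}}\ge\Big(\frac{\mu(h)}{\|h\|_\infty}\Big)^\sigma\ge\Big(\frac{\eps\lambda_m}{20}\Big)^\sigma\ge e^{-\eps\lambda_m},
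\]
where the last inequality follows from \eqref{eq:lambda}. This proves (iv), and completes step $m$.

\medskip
After step $k$, put $w_{S_l}=w_l/2$ for $l\le k$, where $w_l$ is taken to vanish wherever $u_l$ does. The factor $\frac12$ cancels the factor $1+O(\eps)$ in (ii). The types not contained in $F$ are covered by Lemma~\ref{lem:inherit}. So $\nu w$ is $C'$-regular. Since $u_k$ is supported in $\cS$, part (a) of the theorem holds, and (iii) gives $\E[\nu[F]w[F]]\ge2^{-k-1}$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

The constant $C_d$ in Theorem~\ref{thm:main} is effective but very large, mainly because Lemma~\ref{lem:plan} applies Ramsey's theorem to the list of precisions. The lower bound only requires $C_d\ge d-1$, and the correct exponent is unknown even for $d=2$. It seems likely that it grows slowly with the dimension.

\begin{conjecture}
There is an absolute constant $C$ such that $L_d(n)\le2^{n^{Cd}}$ for every $d$ and all sufficiently large $n$.
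\end{conjecture}

One can also ask about the dependence on the density. A set of density $\delta$ contains a subgrid of side $n$ as soon as $N\ge\delta^{-O_d(n^{d-1})}$. Does $N\ge\delta^{-n^{C_d}}$ suffice in Theorem~\ref{thm:density}? Our proof does not give this, since Theorem~\ref{thm:refine} loses a power of the logarithm of the density.

Finally, Gir\~ao, Kronenberg and Scott \cite{GKS} considered a more general problem, in which every pair of cells on a common line receives an arbitrary color. Our method uses the linear order of the entries in an essential way, through the labels and the increasing walks, and it gives no bound for that problem.

\end{document}
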